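\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}

\title[Non-abelian Hodge theory of the flex and Desboves loci]
{The non-abelian Hodge correspondence for the flex and Desboves loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
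\thanks{{\em 2020 Math. Subj. Class.} 32G15, 14H60, 34M60}

\begin{document}

\begin{abstract}
The flex locus of \cite{MMW} and the Desboves locus of \cite{La} are algebraic surfaces in moduli spaces of curves that are totally geodesic for the Teichm\"uller metric. Over each of them, the Hitchin system contains a four-dimensional subsystem. We prove Lam's conjecture that this subsystem is also algebraic in the Betti and de Rham moduli spaces and is invariant under isomonodromic deformations. We also prove that both loci are totally geodesic for the Weil--Petersson metric, although they do not come from a covering construction.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A covering construction gives a subvariety of $\M_{g,n}$ that is totally geodesic for both the Teichm\"uller and the Weil--Petersson metric, and whose Fuchsian groups satisfy algebraic relations. McMullen, Mukamel and Wright \cite{MMW} found a surface in $\M_{1,3}$, the {\em flex locus}, that is totally geodesic for the first metric and is not of this type. Further examples were found in \cite{EMMW}, and recently Lam \cite{La} constructed one in $\M_{3,4}$, the {\em Desboves locus}. These are results about flat geometry. Nevertheless, Lam conjectured that the flex and Desboves loci behave like covering constructions in non-abelian Hodge theory (see \cite{La}, Conjecture 1.10.1), and he gave numerical evidence. He pointed out that they would then be the first Weil--Petersson totally geodesic subvarieties that do not come from coverings.

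Our goal is to prove this conjecture. In both cases the spectral curve is a covering of $\PP^1$ whose monodromy group is a Weyl group. We show that the WKB periods of a suitable family of projective structures lie, to all orders, in the part of the cohomology that corresponds to the reflection representation. The argument goes from local to global. At each branch point, the poles of the remaining periods cancel, because a short root pairs with every coroot not proportional to it to $0$ or $\pm1$. Homogeneity then forces these periods to vanish. The rest of the paper turns this formal identity into exact relations between lengths of curves and draws the consequences.

\subsection{Quadratic differentials}
Let $\T=\T_{g,n}$ be the Teichm\"uller space and $d=3g-3+n$. For a point $x=(A,P)\in\T$ put $Q_x=H^0(A,K_A^2(P))$. We call $q\in Q_x$ {\em principal} if its zeros are simple and it has a pole at every point of $P$. In this case we denote by $X_q\to A$ the double covering on which $q=\omega^2$, and by $H_q$ the anti-invariant part of $H^1(X_q,\C)$. It has dimension $2d$, it carries the intersection pairing $\langle\ ,\ \rangle$, and $H_q^{1,0}=Q_x/\omega$. The map $q\mapsto[\omega]$ gives local coordinates on the space of principal differentials. We identify a cycle on $X_q$ with the anti-invariant part of its Poincar\'e dual.

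\subsection{The flex and Desboves loci}
The flex locus is the closure of the set of $(A,P)\in\M_{1,3}$ that admit a map $\pi:A\to\PP^1$ of degree 3, such that $P$ is linearly equivalent to a fiber and each point of $P$ is the unramified point of a ramified fiber. The Desboves locus is the closure of the family of plane quartics
\begin{equation}\label{desboves}
A:\ aX(Y^3-Z^3)+bY(Z^3-X^3)+cZ(X^3-Y^3)=0,
\end{equation}
with $P$ cut out by $aX+bY+cZ=0$. Here we put $\pi=(X^3+Y^3+Z^3)/(3XYZ)$. In both cases there is a pencil of differentials $q_t\in Q_x$ with
\[
\operatorname{div}(q_t)=\pi^{-1}(t)-P,\qquad t\in\PP^1 .
\]

Let $F$ be one of these loci. By \cite{MMW} and \cite{La}, Theorem 1.2.1, $F$ is the image of a closed complex submanifold $\T_F\subset\T$ of dimension 2 that contains the Teichm\"uller geodesic through any two of its points. Let $W_x\subset Q_x$ be the set of differentials that generate geodesics in $\T_F$, together with $0$. For general $x$, it is the plane spanned by the $q_t$. Since $W_x$ depends continuously on $x$, the Riemann extension theorem shows that the $W_x$ form a holomorphic subbundle $W$ of rank 2 over all of $\T_F$. Let $M\subset W$ be the set of principal differentials and $\F\subset\T_F$ its projection. Both are complements of proper analytic subsets, so they are connected.

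\subsection{The spectral curve}\label{sec:weyl}
For general $x\in\T_F$ and principal $q=q_t$, the composition $X_q\to A\to\PP^1$ has the following properties (see \cite{La}, Sections 1.3, 1.4 and 2).
\begin{enumerate}
\item[(W1)] Its monodromy group is the Weyl group $G$ of type $G_2$ for the flex locus and $F_4$ for the Desboves locus. The sheets are labeled by the set $\Delta$ of short roots, and the involution of $X_q$ is $\gamma\mapsto-\gamma$.
\item[(W2)] The local monodromy at $t$ is $-1$. At the other branch points $u_1,\dots,u_r$ it is a reflection. Here $r=6$ and $r=8$ respectively.
\item[(W3)] The restriction $\omega_\gamma$ of $\omega$ to the sheet $\gamma$ depends linearly on $\gamma$.
\end{enumerate}
The space of odd functions on $\Delta$ is the orthogonal sum of the reflection representation $\mathfrak h$ and a complement $\mathfrak n$. Accordingly, there is an orthogonal decomposition of rational Hodge structures
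\begin{equation}\label{split}
H_q=V_q\oplus N_q,\qquad V_q=H^1(\PP^1,j_*\mathfrak h),\quad N_q=H^1(\PP^1,j_*\mathfrak n),
\end{equation}
where $j$ is the inclusion of the complement of the branch points. By (W2), $\dim V_q=r-\dim\mathfrak h=4$, and by (W3), $[\omega]\in V_q$. Hence in period coordinates $M$ is an open subset of $V_q$. For an arbitrary $q\in M$ we define $V_q=T_qM$ and $N_q=V_q^\perp$. Then $H_q=V_q\oplus N_q$ is a flat decomposition of rational Hodge structures on all of $M$, and $V_q^{1,0}=W_x/\omega$. The {\em square-tiled} differentials, i.e., those with periods in $\Q[i]$, are dense in $M$.

By a {\em cylinder} $C$ of $q$ we mean a maximal flat cylinder in $A$. We use the same letter for its core curve and for a lift of the core to $X_q$. Two cylinders $C,C'$ of $q\in M$ are {\em $M$-parallel} if, for suitable orientations,
\begin{equation}\label{parallel}
aC'-bC\in N_q
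\end{equation}
for some positive integers $a,b$. This means that they stay parallel at all nearby points of $M$, and $b/a$ is the ratio of their circumferences.

\subsection{The non-abelian Hodge correspondence}
Let $\M_B$ be the variety of characters of representations $\pi_1(A\setminus P)\to SL_2(\C)$ with trace $-2$ at the punctures. We fix a theta characteristic. It gives a lift $\rho_x\in\M_B$ of the Fuchsian representation of each $x\in\T$.

Let us regard the points of $P$ as orbifold points of order 2. We denote by $\M_{\Hod,x}\to\C$ the moduli space of semistable logarithmic $\lambda$-connections with nilpotent residues on $SL_2$-bundles on which the orbifold groups act by $-1$. Its fibers at $\lambda=0$ and $\lambda=1$ are $\M_{\Dol,x}$ and $\M_{\dR,x}$. We have the Corlette--Simpson and Riemann--Hilbert correspondences
\[
\CS:\M_{\Dol,x}\to\M_B,\qquad \operatorname{RH}:\M_{\dR,x}\to\M_B .
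\]
The Hitchin section identifies the fiber of the Hitchin map over a principal $q$ with the Prym variety of $X_q\to A$. If $q\in M$, then the summand $V_q$ defines an abelian surface $B_q$ in this fiber. For $x\in\F$, Lam's subsystem is
\[
\cH_{\Dol,x}=\overline{\bigcup_{q\in W_x\cap M}B_q}\ \subset\ \M_{\Dol,x}.
\]
It is an irreducible algebraic variety of dimension 4. Our results are the following.

\begin{theorem}\label{t1}
Let $F$ be the flex locus or the Desboves locus.
\begin{enumerate}
\item[(a)] The Zariski closure $\cH_B$ of $\{\rho_x : x\in\T_F\}$ in $\M_B$ is irreducible of dimension $4$.
\item[(b)] The submanifold $\T_F$ is totally geodesic for the Weil--Petersson metric.
\item[(c)] If $C,C'$ are $M$-parallel cylinders of some $q\in M$, then at every point of $\T_F$ the hyperbolic lengths of their cores have the same ratio as their circumferences.
\end{enumerate}
\end{theorem}

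\begin{theorem}\label{t2}
For every $x\in\F$ we have $\CS(\cH_{\Dol,x})=\cH_B$, and $\cH_{\dR,x}:=\operatorname{RH}^{-1}(\cH_B)$ is an algebraic subvariety of $\M_{\dR,x}$.
\end{theorem}

Since $\cH_B$ does not depend on $x$, the family $\cH_{\dR,x}$ is invariant under isomonodromic deformations along $F$. By definition, $\cH_B$ is invariant under the mapping classes that preserve $\T_F$ and the theta characteristic. Changing the latter twists everything by a character of order 2. Hence the union over all theta characteristics, or the image in the $PSL_2$ character variety, is invariant under the whole of $\pi_1(F)$. These statements together with Theorem \ref{t2} make up Lam's conjecture.

\section{The periods of the WKB series}

This section contains the main step of the proof. We construct a family of projective structures over $\F$ whose WKB periods lie in $V_q$.

\subsection{The WKB series}
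A projective structure $T$ with developing map $f$ is described in a local coordinate $z$ by the operator $\partial_z^2-U$, where $U=-\frac12\{f,z\}$ and $\{\ ,\ \}$ is the Schwarzian derivative. We consider only {\em parabolic} structures, i.e., $U=-\frac1{4z^2}+O(z^{-1})$ at the points of $P$. They form an affine space $\cP_x$ over $Q_x$, and these spaces form a bundle $\cP\to\T$. The holonomy map $\Hol:\cP\to\M_B$ is a local biholomorphism (see \cite{Lu}).

Let $q=Q\,dz^2$ be principal. The WKB series of $T+\hbar^{-2}q$ is the unique series $S=s\,dz=\sum_{k\ge0}S_k\hbar^{2k}$ with $S_0=\omega$ and
\begin{equation}\label{wkb}
s^2=Q+\hbar^2\Big(U+\frac12\Big\{\int s\,dz,\,z\Big\}\Big).
\end{equation}
Equivalently, $s^{-1/2}\exp(\pm\hbar^{-1}\int S)$ are formal solutions of $\psi''=(\hbar^{-2}Q+U)\psi$. Equation \eqref{wkb} is independent of the coordinate. Each $S_k$ is an anti-invariant meromorphic form on $X_q$ with poles only at the fixed points of the involution. It therefore has no residues and defines a class $\Pi_k(T,q)\in H_q$, homogeneous in $q$ of degree $\frac12-k$. With $w=\int\omega$ we have
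\begin{equation}\label{S1}
S_1=\frac{U+\frac12\{w,z\}}{2\sqrt Q}\,dz,\qquad
\Pi_1(T+q',q)=\Pi_1(T,q)+\Big[\frac{q'}{2\omega}\Big].
\end{equation}

\begin{proposition}\label{formal}
There is a holomorphic family of affine planes $\cP_{F,x}\subset\cP_x$, $x\in\F$, parallel to $W_x$, such that for every $T\in\cP_x$ and every principal $q\in W_x$
\[
T\in\cP_{F,x}\iff\Pi_1(T,q)\in V_q\iff\Pi_k(T,q)\in V_q\ \text{ for all }k .
\]
\end{proposition}

The total space $\cP_F$ of this family is a connected manifold of dimension 4. By its characterization, it is invariant under all mapping classes that preserve $\T_F$.

\subsection{The local models}
We need two models, indexed by $\kappa\in\{0,1\}$:
\begin{equation}\label{model}
\hbar^2\psi''=\Big(y^2-E-\frac{\kappa\hbar^2}{4y^2}\Big)\psi .
\end{equation}
The first is the Weber equation. The second is a Whittaker equation written on a double covering. Normal forms of the following kind are due to \cite{AKT,KKKT}. We include a proof of the version that we use.

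\begin{lemma}\label{normal}
Let $Q(z,t)$ and $U(z)$ be holomorphic germs with $Q(z,0)=z^2$, both even in $z$ if $\kappa=1$. There are series $y=\sum y_k(z,t)\hbar^{2k}$ and $E=\sum E_k(t)\hbar^{2k}$, whose coefficients are holomorphic germs, such that $y_0(z,0)=z$, $E_0(0)=0$, $y$ is odd in $z$ if $\kappa=1$, and
\[
Q+\hbar^2\Big(U-\frac{\kappa}{4z^2}\Big)
=(y')^2\Big(y^2-E-\frac{\kappa\hbar^2}{4y^2}\Big)-\frac{\hbar^2}{2}\{y,z\}.
\]
\end{lemma}
\proof
Let $\mathcal A_0$ be the Banach algebra of power series that converge absolutely on a small closed disc, and let $\mathcal A_1=\{y : y'\in\mathcal A_0\}$. Consider the polynomial map
\[
\Psi:\mathcal A_1\times\C\to\mathcal A_0,\qquad\Psi(y,E)=(y')^2(y^2-E).
\]
Its differential at $(z,0)$ is $(\eta,e)\mapsto2z(z\eta)'-e$, which is an isomorphism. It is also an isomorphism from the pairs with $\eta$ odd onto the even series. The inverse function theorem gives $(y_0,E_0)$. For $k\ge1$ the equation says that $d\Psi_{(y_0,E_0)}(y_k,E_k)$ equals an expression in the previous coefficients. This expression is holomorphic, and even if $\kappa=1$, because $(y'/y)^2-z^{-2}$ is holomorphic for odd $y$. After shrinking the disc and the range of $t$, we can solve for $(y_k,E_k)$.
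\qed

\medskip
Let $s\,dy$ be the WKB series of \eqref{model}. For $|y|^2>|E|$, let $I_\kappa(y,E)$ be half of its integral along a path that starts over $y$, goes around the turning point $\sqrt E$, and ends over $y$ on the sheet where $s=y-\frac{E}{2y}+O(y^{-3})$. Then
\begin{equation}\label{voros}
I_\kappa(y,E)=J_\kappa(y,E)+\Lambda_\kappa(E),\qquad
J_\kappa=\frac{y^2}2-\frac E2\log y+O(y^{-2}),
\end{equation}
where $J_\kappa$ is the termwise primitive of the expansion of $s$ at $y=\infty$. The coefficients of $J_\kappa$ are holomorphic at $E=0$. By direct integration of the leading term and homogeneity of the others, the {\em Voros coefficient} $\Lambda_\kappa$ has the form
\begin{equation}\label{voros-form}
\Lambda_\kappa(E)=\frac E4\log E+\sum_{k\ge0}c_{\kappa,k}\,\hbar^{2k}E^{1-2k}.
\end{equation}
The constants were computed in \cite{Ta,KT}. We need only the following relation, which we derive by the ladder operator method of those papers.

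\begin{lemma}\label{duplication}
We have $\Lambda_1(2E)=2\Lambda_0(E)+\frac12E\log2$.
\end{lemma}
\proof
Put $D=\hbar^2\partial_y^2-y^2+\kappa\hbar^2/(4y^2)$ and $L=D+2y^2+2\hbar y\partial_y+\hbar$. Then $[D,L]=4\hbar L$, so $L$ maps solutions of \eqref{model} to solutions with parameter $E-4\hbar$. The formal solutions $\psi_\pm$ satisfy $\hbar\psi_\pm'=p_\pm\psi_\pm$, where $p_\pm=\pm s-\hbar s'/(2s)$. Hence
\[
L\psi_\pm=2K_\pm\psi_\pm,\qquad K_\pm=y^2+yp_\pm+\tfrac12(\hbar-E),
\]
and so $s(y,E-4\hbar)-s(y,E)=\frac\hbar2\,\partial_y\log(K_+/K_-)$. The leading term $\frac12(y\pm\sqrt{y^2-E})^2$ of $K_\pm$ does not vanish, and $\log(K_+/K_-)$ changes sign around the turning point. Therefore
\[
I_\kappa(y,E-4\hbar)-I_\kappa(y,E)=\tfrac\hbar2\log(K_+/K_-).
\]
The Riccati equation for $p_\pm$ gives, as $y\to\infty$,
\[
K_+\sim2y^2,\qquad K_-\sim\frac{(E-\hbar)(E-3\hbar)+\kappa\hbar^2}{8y^2}.
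\]
Comparing with \eqref{voros}, we get
\[
\Lambda_\kappa(E)-\Lambda_\kappa(E-4\hbar)=\frac\hbar2\log\frac{(E-\hbar)(E-3\hbar)+\kappa\hbar^2}{16}.
\]
For $\kappa=1$ the numerator is $(E-2\hbar)^2$. It follows that $\Lambda_1(2E)-2\Lambda_0(E)-\frac12E\log2$ is invariant under $E\mapsto E-4\hbar$. It has the form $\sum_{k\geq 0} c_k\hbar^{2k}E^{1-2k}$, and its lowest term must have zero derivative, so it vanishes.
\qed

\subsection{Cancellation of the poles}
Let $x\in\T_F$ be general and let $u$ be one of the points $u_1,\dots,u_r$. Choose a coordinate on $\PP^1$ in which $u=0$ and $\infty$ is not a branch point, and write $q_t=(\pi-t)q_\infty$. All estimates below are for $t\to0$ in a sector.

\begin{lemma}\label{cancel}
Let $T\in\cP_x$ and $k\ge1$. Suppose that $\Pi_i(T,q)\in V_q$ for all $i<k$ and all principal $q\in W_x$. Then for every locally constant cycle $\delta\in N_{q_t}$ we have $\oint_\delta S_k=O(\log|t|)$.
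\end{lemma}
\proof
Let the reflection $s_\alpha$ be the local monodromy at $u$. The points of $\pi^{-1}(u)$ correspond to the orbits of $s_\alpha$ on $\Delta/\pm1$. There are three cases.
\begin{enumerate}
\item[(i)] $\langle\gamma,\alpha^\vee\rangle=0$. Here $\pi$ is unramified and $q_t$ has one simple zero nearby, so nothing degenerates.
\item[(ii)] $\langle\gamma,\alpha^\vee\rangle\ne0$ and $\gamma\ne\pm\alpha$. Here $\pi$ is simply ramified and two zeros of $q_t$ collide. Lemma \ref{normal} applies with $\kappa=0$.
\item[(iii)] $\gamma=\pm\alpha$. This is a point of $P$ at which $\pi$ is unramified, and a zero collides with the pole. On the local double covering $\pi=z^2$, the term $-1/(4\pi^2)$ of the potential becomes $-1/(4z^2)$. Lemma \ref{normal} applies with $\kappa=1$.
\end{enumerate}
Let us number the points of types (ii) and (iii) by $j$. At the $j$th point put $e_j=E$ in case (ii) and $e_j=E/2$ in case (iii), and write $e_j=\sum e_{j,i}(t)\hbar^{2i}$. We work modulo $\hbar^{2k+2}$, so all germs are defined on fixed small discs $D_j\subset A$. By the covariance of \eqref{wkb}, on $D_j$ the series $S$ is the pull-back of the WKB series of the model. In particular, if $\alpha_j$ is a suitable lift of $\partial D_j$, then in both cases
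\begin{equation}\label{Aperiod}
\oint_{\alpha_j}S=-\pi\sqrt{-1}\,e_j .
\end{equation}

We claim that the leading terms $e_{j,0}$ agree up to sign. Using (W3), let us define $\omega_\alpha$ by linearity. Up to sign, $\oint_{\alpha_j}\omega$ is twice the integral of $\omega$ between the two colliding points. In case (iii) this integral is $\int_t^0\omega_\alpha$. In case (ii) it is
\[
\int_t^0(\omega_\gamma-\omega_{s_\alpha\gamma})=\langle\gamma,\alpha^\vee\rangle\int_t^0\omega_\alpha=\pm\int_t^0\omega_\alpha,
\]
since $\gamma$ is short. The substitution $y\mapsto\sqrt{-1}\,y$ changes the sign of $E$, so we may assume that $e_{j,0}=e$ for all $j$. The same computation applies at all nearby points of $M$. Hence $\alpha_j-\alpha_{j'}$ annihilates $V_{q_t}$. By \eqref{Aperiod} and the hypothesis,
\begin{equation}\label{agree}
e_{j,i}\ \text{ is independent of }j\text{ for all }i<k .
\end{equation}

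The preimage of $D_j$ in $X_{q_t}$ is an annulus. We decompose $\delta$ into arcs that stay away from all zeros and poles, and arcs that cross one of these annuli between two conjugate points. The integrals of $S$ along the former are holomorphic at $t=0$. Along the latter they are equal to $2I_\kappa(y,E)$, with $y$ evaluated at a point of $\partial D_j$. By \eqref{voros} and Lemma \ref{duplication},
\[
\oint_\delta S=\sum_jn_j\Lambda_0(e_j)+\big(\text{terms holomorphic at }t=0\big)
\]
for some constants $n_j$. At order $\hbar^0$ the left side vanishes, while $e\log e$ is not holomorphic. Hence $\sum n_j=0$. By \eqref{voros-form}, the coefficient of $\hbar^{2k}$ in $\Lambda_0(e_j)$ is the sum of $e_{j,k}(\frac14\log e+\text{const})$ and an expression in $e_{j,0},\dots,e_{j,k-1}$. By \eqref{agree}, the latter expressions cancel in the sum over $j$.
\qed

\subsection{Proof of Proposition \ref{formal}}
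Assume first that $x$ is general. Let $W'_x$ be the set of $q'\in Q_x$ such that the restrictions of $q'/\omega$ to the sheets form a vector of $\mathfrak n$. Changing $q\in W_x$ multiplies all $\omega_\gamma$ by the same function. Hence $W'_x$ does not depend on $q$, and $N_q^{1,0}=W'_x/\omega$.

Suppose that $T$ and $k$ satisfy the hypothesis of Lemma \ref{cancel}. Note that for $k=1$ every $T$ does. Let $\xi(q)$ be the component of $\Pi_k(T,q)$ in $N_q$. For $q'\in W'_x$, the function
\[
q\mapsto\langle\xi(q),[q'/\omega]\rangle
\]
is holomorphic on the complement of $r$ lines in $W_x\cong\C^2$. The periods of $q'/\omega$ grow at most logarithmically near these lines, and by Lemma \ref{cancel} so do those of $\xi(q)$. Hence the function extends holomorphically to $W_x$. It is homogeneous of degree $-k$, so it vanishes.

Since $N_q^{1,0}$ is Lagrangian in $N_q$, we get $\xi(q)=[\eta(q)/\omega]$, where $\eta(q)\in W'_x$ is holomorphic in $q$ and homogeneous of degree $1-k$. By the Cauchy--Schwarz inequality and the Riemann bilinear relations,
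\[
\Big(\int_A|\eta(q_t)|\Big)^2\le\int_A|q_t|\cdot\int_A\frac{|\eta(q_t)|^2}{|q_t|}=O(\log^2|t|).
\]
Therefore $\eta$ extends to $W_x$ as well. It is constant if $k=1$, and it is zero if $k\ge2$.

Let us take $k=1$ and define $\cP_{F,x}=T-2\eta+W_x$. By \eqref{S1}, the first equivalence in the proposition holds. The second one follows by induction on $k$.

Near an arbitrary point of $\F$, choose holomorphic sections $T$ of $\cP$ and $q$ of $M$. The component of $\Pi_1(T,q)$ in $N_q$ is of type $(1,0)$ on a dense set, and hence everywhere. So the same formula extends $\cP_F$ holomorphically, and the inclusions $\Pi_k\in V_q$ follow by continuity. The first equivalence again follows from \eqref{S1}. \qed

\section{From formal to exact}

We now prove that $\Hol(\cP_F)$ is contained in an algebraic variety of dimension 4.

\subsection{The complex length of a cylinder}
Let $C$ be a cylinder of a principal differential $q$, and put $Z=\oint_C\omega$. In the flat coordinate $w$ on $C$, the structure $T+\hbar^{-2}q$ has potential $\hbar^{-2}+U(w)$, where $U$ has period $Z$. Let $\hbar\to0$ along a ray on which $\operatorname{Re}(Z/\hbar)\ne0$. On a closed geodesic of $C$, the operator $(\partial_w+2/\hbar)^{-1}$ has norm $O(\hbar)$ on continuous periodic functions. Hence the iteration
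\begin{equation}\label{iteration}
r\mapsto(\partial_w+2/\hbar)^{-1}(U-r^2),
\end{equation}
started at $r=0$, converges. It gives a periodic solution $p=\hbar^{-1}+r$ of the Riccati equation $p'+p^2=\hbar^{-2}+U$. Put $\ell_C=2\oint_Cp\,dw$. Up to sign, the eigenvalues of the holonomy along $C$ are $e^{\pm\ell_C/2}$. In particular, for every integer $b$, the function $\cosh(b\ell_C)$ is a polynomial in the trace, so it is regular on $\M_B$.

The truncations of $\hbar^{-1}s-s'/(2s)$ solve the Riccati equation to arbitrarily high order. Since \eqref{iteration} is a contraction, we get the asymptotic expansion
\begin{equation}\label{asymptotic}
\ell_C\sim\frac2\hbar\oint_CS ,
\end{equation}
locally uniformly in any holomorphic parameters.

\subsection{The length relations}
To make \eqref{asymptotic} exact, we expand in a plumbing parameter. Such a double expansion is familiar from the study of classical conformal blocks (see, e.g., \cite{MM}).

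\begin{proposition}\label{exact}
If $C,C'$ are cylinders of some $q\in M$ that satisfy \eqref{parallel}, then the function $f=\cosh(a\ell_{C'})-\cosh(b\ell_C)$ vanishes on $\Hol(\cP_F)$.
\end{proposition}
\proof
The hypothesis is an open condition on $q\in M$, and $\cP_F$ is connected. So it is enough to prove that $f$ vanishes on $\cP_{F,x}$ whenever $q\in W_x$ is square-tiled. After rescaling $q$, we may assume that $C$ and $C'$ are horizontal.

Let us apply to $q$ the real linear maps $1\mapsto1$, $\sqrt{-1}\mapsto\sigma$, where $\operatorname{Im}\sigma>0$. We obtain a holomorphic family $(A_\tau,q_\tau)$ in $M$. Up to the marking, this family and the decomposition \eqref{split} depend only on $\tau=e^{2\pi\sqrt{-1}\sigma/m_0}$, for a sufficiently divisible $m_0$. Each horizontal cylinder is given by
\begin{equation}\label{plumbing}
\zeta\zeta'=\tau^m,\qquad|\zeta|,|\zeta'|<1,\qquad\zeta=e^{2\pi\sqrt{-1}w/c},
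\end{equation}
where $c$ is its circumference and $m$ is a positive integer. Thus we have a family of stable pointed curves over the disc $|\tau|<1$. Let $\mathcal K$ be its relative dualizing sheaf.

We call a holomorphic family of parabolic structures $T_\tau$ {\em regular} if it extends over the smooth part of the central fiber and its potential in each flat coordinate $w$ is holomorphic on the surface \eqref{plumbing}. Locally, the regular families form a torsor under $\mathcal K^2(P)$. This sheaf has no $H^1$ on a stable pointed curve, and the disc is Stein. Hence there is a regular family $T_\tau$ through any given $T\in\cP_{F,x}$.

By Proposition \ref{formal}, for $\tau\ne0$ the component of $\Pi_1(T_\tau,q_\tau)$ in $N_{q_\tau}$ has the form $[\eta_\tau/\omega]$. The family $T_\tau-2\eta_\tau$ lies in $\cP_F$ and still passes through $T$. By \eqref{S1}, the periods of $\Pi_1(T_\tau,q_\tau)$ are $O(\log|\tau|)$. The bilinear relations then show that $\eta_\tau=O(\log|\tau|)$ away from the nodes. So $\eta_\tau$ extends over the smooth part of the central fiber, and by normality also over the nodes. We may therefore assume that $T_\tau$ is regular and lies in $\cP_F$.

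Let us compute $\ell_C$ for $T_\tau+\hbar^{-2}q_\tau$ on the geodesic $|\zeta|=\frac12$, with $\tau$ in a small disc and $\hbar>0$ small. By regularity, $U=\sum U_{kn}\tau^k\zeta^n$, where $k\ge0$ and $n\ge-k$. The iteration \eqref{iteration} preserves this condition, so $p=\sum p_{kn}\tau^k\zeta^n$ has the same form. The Riccati equation gives $p_{00}^2=\hbar^{-2}+U_{00}$ and, for $(k,n)\ne(0,0)$,
\[
\big(2p_{00}+2\pi\sqrt{-1}\,n/c\big)\,p_{kn}=U_{kn}-\sum p_{k'n'}\,p_{k-k',n-n'} .
\]
The sum is finite and involves only coefficients for which $n+2k$ is smaller. Hence every $p_{kn}$ is a rational function of $p_{00}$, so it is meromorphic at $\hbar=0$. The same is then true for all Taylor coefficients in $\tau$ of $\ell_C=2c\sum_kp_{k0}\tau^k$, and similarly for $\ell_{C'}$.

By \eqref{parallel}, \eqref{asymptotic} and Proposition \ref{formal}, $a\ell_{C'}-b\ell_C=O(\hbar^i)$ for all $i$, uniformly in $\tau$. Its Taylor coefficients in $\tau$ are meromorphic in $\hbar$ and vanish to infinite order, so they are zero. Thus $f$ vanishes at $T_\tau+\hbar^{-2}q_\tau$ for small $\tau$ and small $\hbar>0$. By analytic continuation in $\sigma$ and $\hbar^{-2}$, it vanishes at $T$.
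\qed

\subsection{Explicit curves}\label{sec:explicit}
We will use a few explicit points of the two loci. For a general cubic polynomial $h$, the curve
\begin{equation}\label{flex}
v^3-3v=h(z),\qquad\pi=z,\qquad P=\{v=2\}
\end{equation}
belongs to the flex locus, because $v^3-3v-2=(v-2)(v+1)^2$. Here
\[
q_t=\frac{(z-t)\,dz^2}{(v-2)(v^2-1)^2}.
\]

In the Desboves case, take $(a,b,c)=(1,-1,0)$ in \eqref{desboves}. In the coordinates $z=(X-Y)/(X+Y)$ and $v=2Z/(X+Y)$ we get the smooth curve
\begin{equation}\label{picard}
v^3=1-z^4,\qquad P=\{z=0\}\cup\{z=\infty\}.
\end{equation}
The plane $W_x$ is spanned by
\[
q^*=\frac{dz^2}{z(1+z^2)},\qquad q^{**}=\frac{(3+6z^2-z^4)\,dz^2}{z\,v^4},
\]
which correspond to $XYZ$ and $X^3+Y^3+Z^3$. The differential $q^{**}$ is principal, so this point lies in $\F$.

\begin{lemma}\label{three}
Some $q\in M$ has three cylinders with disjoint core curves.
\end{lemma}
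\proof
In the flex case, let $h$ tend to $z^3-3z$. The limit curve is the union of a line and a conic, with nodes at $(z,v)=\pm(1,1)$. Two points of $P$ collide at the point $(-1,2)$ of the conic, and the third one lies on the line. For general $t$, the limit of $q_t$ has double poles at the two nodes and at $(-1,2)$. The closed geodesics around these poles persist on the nearby smooth curves, where they are pairwise non-isotopic in $A\setminus P$.

In the Desboves case, consider $q^*$ on the $z$-line. The positive real axis and the left half of the unit circle are horizontal saddle connections, and their complement is a cylinder. Its core encloses exactly three branch points $-1,\pm\sqrt{-1}$ of \eqref{picard}, so it lifts to three cylinders. They persist on the nearby principal differentials of $W_x$.
\qed

\subsection{The Zariski closure}
We recall Wright's cylinder deformation theorem (\cite{Wr}, Theorem 5.1). If $\mathcal C$ is an equivalence class of $M$-parallel cylinders of $q\in M$, then shearing all cylinders in $\mathcal C$, while keeping the rest of the surface fixed, gives a path in $M$. In particular, if $h_C$ denotes the height of $C$, then
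\begin{equation}\label{wright}
\sum_{C\in\mathcal C}h_C\,C\in V_q .
\end{equation}

\begin{lemma}\label{span}
For some $q\in M$, the classes \eqref{parallel} span $N_q$.
\end{lemma}
\proof
Let $L_q\subset N_q$ be their span. We first prove that $L_q\ne0$ for some $q$. Note that distinct cylinders with disjoint cores give linearly independent classes in $H_q$. Indeed, each component of the complement of the cores in $A$ contains a simple zero or pole, so its preimage in $X_q$ is connected. Hence no non-zero anti-invariant combination of the lifts is a boundary. If $L_q=0$ for all $q$, then each equivalence class consists of one cylinder, and by \eqref{wright} every cylinder lies in $V_q$. Lemma \ref{three} then gives an isotropic subspace of dimension 3 in $V_q$, which is impossible.

Since cylinders persist, the set where $\dim L_q$ is maximal is open and $L_q$ is flat on it. This set is invariant under $GL_2^+(\R)$, so by ergodicity it has full measure. By \cite{EMM}, a closed invariant subset of a stratum is a finite union of affine invariant submanifolds. So the complement of our set lies in a proper analytic subset of $M$. Therefore, for general $x$ and $t$, the non-zero subspace $L_{q_t}$ is invariant under the monodromy with respect to $t$.

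It remains to see that this monodromy is irreducible on $N_{q_t}$. The orbits of the stabilizer of $\gamma\in\Delta$ on $\Delta$ are the level sets of the inner product with $\gamma$. So the odd functions invariant under this stabilizer form a space of dimension 2. By Frobenius reciprocity, $\dim\operatorname{End}_G(\mathfrak h\oplus\mathfrak n)=2$, i.e., $\mathfrak n$ is irreducible. Since $q_t=(\pi-t)q_\infty$, the local system $t\mapsto N_{q_t}$ is the middle convolution of the local system $\mathfrak n$ of $q_\infty$ with the quadratic Kummer sheaf. Middle convolution preserves irreducibility (see \cite{Ka}, Chapter 3), and the lemma follows.
\qed

\begin{proposition}\label{algebraic}
The Zariski closure $\cH$ of $\Hol(\cP_F)$ is irreducible of dimension $4$.
\end{proposition}
\proof
Since $\cP_F$ is a connected manifold of dimension 4 and $\Hol$ is a local biholomorphism, $\cH$ is irreducible and $\dim\cH\ge4$. Choose $q_0\in M$ and classes $a_iC_i'-b_iC_i$, $1\le i\le2d-4$, as in \eqref{parallel} that form a basis of $N_{q_0}$. Choose a local holomorphic section $T$ of $\cP\to\T$ that maps $\F$ into $\cP_F$, and let $\hbar\to0$ along a general ray.

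Consider the structures $T+\hbar^{-2}q$, for all principal $q$ near $q_0$. By \eqref{asymptotic}, the functions $\frac\hbar2(a_i\ell_{C_i'}-b_i\ell_{C_i})$ converge uniformly to linearly independent period coordinates. So for small $\hbar$ their differentials are independent at $T+\hbar^{-2}q_0\in\cP_F$. By Proposition \ref{exact}, the regular functions
\[
\cosh(a_i\ell_{C_i'})-\cosh(b_i\ell_{C_i})
=2\sinh\frac{a_i\ell_{C_i'}+b_i\ell_{C_i}}2\,\sinh\frac{a_i\ell_{C_i'}-b_i\ell_{C_i}}2
\]
vanish on $\cH$. At our point the first factor is not zero, because its argument has non-zero real part. Hence these $2d-4$ functions have independent differentials at a point of $\cH$, and $\dim\cH\le4$.
\qed

\section{The Fuchsian structures}

Let $T^{\rm F}_x\in\cP_x$ be the Fuchsian projective structure of $x$. We will show that $T_x^{\rm F}\in\cP_F$ for all $x\in\F$. We do this first at one point and then move by earthquakes.

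\subsection{Two symmetric curves}

\begin{lemma}\label{anchor}
There is a point $x_0\in\F$ such that $T^{\rm F}_{x_0}\in\cP_F$.
\end{lemma}
\proof
An automorphism of $x$ that preserves $W_x$ also preserves $\T_F$, which is the union of the geodesics generated by $W_x$. So it preserves $\cP_{F,x}$, and it fixes $T^{\rm F}_x$. By averaging over a group of such automorphisms, we find an invariant $\nu\in Q_x$ such that $T^{\rm F}_x+\nu\in\cP_{F,x}$.

In the flex case, take $h=z^3$ in \eqref{flex} and the group generated by $z\mapsto e^{2\pi\sqrt{-1}/3}z$. The space $Q_x$ consists of the products of $dz^2/((v-2)(v^2-1)^2)$ with linear combinations of $1,z,v$. The only invariant differentials are the multiples of $q_0$. Hence $\nu\in W_x$, and we are done.

In the Desboves case, take the curve \eqref{picard} and the group of order 6 generated by $z\mapsto-z$ and $v\mapsto e^{2\pi\sqrt{-1}/3}v$. The invariant differentials are $\nu=c\,dz^2/(1-z^4)$, and we must show that $c=0$. The Fuchsian structure is pulled back from the $z$-line with cusps at $0,\infty$ and points of order 3 at $z^4=1$. It is determined by its invariance under $z\mapsto\sqrt{-1}\,z$. Hence the potential of $T^{\rm F}_x+\nu$ in the coordinate $z$ is
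\begin{equation}\label{potential}
U=-\frac1{4z^2}-\frac{32\,z^2}{9(1-z^4)^2}+\frac c{1-z^4}.
\end{equation}

At the point $z=1$ of $A$, the differential $q^*$ has a zero of order 4. Let $\delta$ be a lift of a small circle around this point to the spectral curve of $q^*+\epsilon q^{**}$. We claim that $\delta$ annihilates $V$.

The involution $z\mapsto-z$ acts on $W_x$ by $-1$. So it lifts to automorphisms of the spectral curves that multiply $\omega$ by $\sqrt{-1}$. As $q$ varies in $W_x$, the classes $[\omega]$ therefore span a subspace $L\subset V$ with $L\cap\overline L=0$. Since $L$ contains $V^{1,0}$, we have $\dim L=2$ and $V=L\oplus\overline L$. In particular, the periods of $\omega$ span a 2-dimensional space of functions of $\epsilon$. As $\epsilon\to0$, the period along a cylinder of $q^*$ has a non-zero limit. The period along a cycle around two adjacent zeros near $z=1$ is asymptotic to a non-zero multiple of $\epsilon^{3/4}$. The period along $\delta$ is $O(\epsilon)$, so it must vanish identically. Thus the real cycle $\delta$ annihilates $L$, which proves the claim.

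By Proposition \ref{formal}, $\oint_\delta S_1=0$. Letting $\epsilon\to0$ in \eqref{S1}, we get
\[
\operatorname{Res}_{z=1}\,U\sqrt{z(1+z^2)}\,dz=0 .
\]
The first term of \eqref{potential} is regular at $z=1$. The second term does not contribute either, because the logarithmic derivative of $z^{5/2}(1+z)^{-2}(1+z^2)^{-3/2}$ at $z=1$ is $\frac52-1-\frac32=0$. Hence $c=0$.
\qed

\subsection{Earthquakes}

\begin{proposition}\label{fuchsian}
We have $T^{\rm F}_x\in\cP_F$ for all $x\in\F$.
\end{proposition}
\proof
Let $\cB$ be the image under $\Hol$ of a small neighborhood of $T^{\rm F}_{x_0}$ in $\cP_F$. By Proposition \ref{algebraic}, it is a smooth local branch of $\cH$ at $\rho_{x_0}$.

Let $q\in M$ be square-tiled and let $\mathcal C$ be an equivalence class of its horizontal cylinders, with heights $h_C$ and circumferences $c_C$. Put $\mu=\sum_{C\in\mathcal C}h_CC$. By Wright's theorem and \eqref{wright}, for sufficiently divisible $m$ the product $D$ of the Dehn twists about the curves $C\in\mathcal C$, with exponents $mh_C/c_C$, maps $q$ into $M$ and preserves $V$. Hence $D$ preserves $\T_F$ and $\cP_F$. We may assume that all exponents are even, so that $D$ also preserves the theta characteristic and $\cH$.

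For $\rho\in\cB$, let us choose the complex lengths $\ell_C(\rho)$ close to the hyperbolic lengths at $x_0$. By Proposition \ref{exact}, the ratio $l=\ell_C(\rho)/c_C$ does not depend on $C\in\mathcal C$. Therefore
\[
D^k\rho=E_\mu(kml)\rho,\qquad k\in\mathbb Z,
\]
where $E_\mu(s)$, $s\in\C$, is the complex earthquake along $\mu$. A regular function on $\M_B$ restricts on the curve $E_\mu(s)\rho$ to a Laurent polynomial in $e^{s/m'}$, for some integer $m'$. Since $\operatorname{Re}l>0$, the whole curve lies in $\cH$. So the holomorphic vector field $e_\mu$ that generates $E_\mu$ is tangent to $\cB$ at the points where $\cB$ is the only branch of $\cH$, and by continuity at all points of $\cB$.

Let $L\subset T_{x_0}\T$ be the real span of all vectors $e_\mu(\rho_{x_0})$ obtained in this way. The map that sends a measured lamination to its earthquake vector at $x_0$ is continuous and injective (see \cite{Ke}). The horizontal lamination of a square-tiled $q\in M$ is a sum of disjoint multicurves $\mu$ as above, so it is sent into $L$. By density, the same is true for every $q\in W$. By \cite{HM}, the horizontal lamination determines $q\in W_{x_0}$. Thus we obtain a continuous injection $W_{x_0}\to L$, and so $\dim_\R L\ge4$.

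The flows of four of the fields $e_\mu$ for small real times therefore sweep out a real 4-dimensional submanifold of $\cB$ that consists of Fuchsian representations $\rho_x$. Since $\Hol$ is injective near $T^{\rm F}_{x_0}$, we get $T^{\rm F}_x\in\cP_F$ for all these $x$. They form an open subset of $\F$. The proposition follows, because $T^{\rm F}_x$ is real analytic in $x$ and $\F$ is connected.
\qed

\subsection{Proof of Theorem \ref{t1}}
For $x\in\F$, let $\cB_x$ be the image of a small neighborhood of $T^{\rm F}_x$ in $\cP_F$. It has complex dimension 4 and contains the real points $\rho_{x'}$ for all $x'\in\T_F$ near $x$. So it is the complexification of the real manifold $\T_F$. In particular, it is invariant under complex conjugation, and $\cH_B=\cH$. Part (a) now follows from Proposition \ref{algebraic}, and part (c) from Proposition \ref{exact}.

The differential of $\Hol$ along the fiber $\cP_x$ gives the Eichler--Shimura decomposition $T_{\rho_x}\M_B=Q_x\oplus\overline{Q_x}$. Up to a universal constant, the real vector $q+\bar q$ corresponds to the Beltrami differential $\bar q/\varrho$, where $\varrho$ is the hyperbolic metric (see \cite{Ah}). The tangent space of $\cB_x$ contains $W_x$ and is invariant under conjugation, so
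\begin{equation}\label{tangent}
T_{\rho_x}\cB_x=W_x\oplus\overline{W_x}.
\end{equation}
Hence $T_x\T_F=\{\bar q/\varrho : q\in W_x\}$. In other words, the conormal space of $\T_F$ is the orthogonal complement of $W_x$ for the Weil--Petersson product on $Q_x$. By continuity this holds for all $x\in\T_F$.

Thus the restriction of $T^*\T$ to $\T_F$ is an orthogonal sum of two holomorphic subbundles. Both are then parallel for the Chern connection, which is the Levi-Civita connection since the metric is K\"ahler. So the second fundamental form of $\T_F$ vanishes, which proves (b). \qed

\section{The twistor lines}

This section proves Theorem \ref{t2}. We fix $x\in\F$ and omit it from the notation for the moduli spaces.

\subsection{The twistor space}
We use the following facts of non-abelian Hodge theory with nilpotent residues. The superscript $\circ$ denotes the smooth open subset of stable objects whose residues are all non-zero.
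\begin{enumerate}
\item[(T1)] The monodromy of $\lambda^{-1}\nabla$ identifies the part of $\M_\Hod$ over $\C^*$ analytically with $\C^*\times\M_B$. The harmonic metric of a polystable Higgs bundle defines a holomorphic {\em preferred section} of $\M_\Hod\to\C$. These sections give a homeomorphism $\C\times\M_\Dol\to\M_\Hod$, which preserves the subsets $\M^\circ$ (see \cite{S1,S2,BBT}). We denote by $\CS_\lambda:\M_\Dol\to\M_B$ the resulting homeomorphisms, so that $\CS=\CS_1$.
\item[(T2)] Gluing $\M^\circ_\Hod$ to its conjugate gives Deligne's twistor space over $\PP^1$, with the real structure $(\lambda,\rho)\mapsto(-1/\bar\lambda,\bar\rho)$. The preferred sections extend to real sections. Their normal bundle is $\cO(1)^{2d}$, by the purity of the intersection cohomology of the adjoint harmonic bundle (see \cite{S2,Sa,Mo}).
\item[(T3)] The quotient by $\C^*$ of the complement of the nilpotent cone in $\M_\Hod$ is a complete variety that contains $\M_\dR$ as an open subset (see \cite{S2}, Section 11, and \cite{CH}).
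\end{enumerate}
By (T2) and Kodaira's deformation theorem, the real sections near a preferred one form a real analytic manifold, and evaluation at any $\lambda$ maps it diffeomorphically onto an open subset of the fiber. By (T1) and the invariance of domain, all these sections are preferred. In particular, $\CS_\lambda$ is a real analytic diffeomorphism on $\M^\circ_\Dol$.

Since $\rho_x$ is a variation of Hodge structure, its preferred section $\Sigma$ is the closure of $\C^*\times\{\rho_x\}$. The normal bundle of $\Sigma$ is the Rees bundle of the Eichler--Shimura Hodge structure.

\subsection{Isomonodromy at $\lambda=0$}
After rescaling the time by $\lambda$, the isomonodromic flows degenerate to the Hitchin flows (see \cite{BF,Ch}). We use this to extend $\cB_x$ to $\lambda=0$.

\begin{lemma}\label{extend}
Near $\Sigma$, the manifold $\C^*\times\cB_x$ extends to a submanifold of $\M_\Hod$ that is smooth over $\C$. Its fiber at $\lambda=0$ is contained in $\cH_\Dol$.
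\end{lemma}
\proof
We choose local coordinates $s_1,\dots,s_d$ on $\T$ at $x$ by Schiffer variations. That is, we cut out discs around $d$ general points of $A\setminus P$ and glue them back by $z_j\mapsto z_j+s_j/z_j$. Let $u\mapsto s(u)$, $u\in\C^2$, be a chart of $\F$ centered at $x$. Let $T(u)$ be a holomorphic section of $\cP_F$ with $T(0)=T^{\rm F}_x$, and let us trivialize $W$ near $x$.

Given $(\lambda,u,q)$, consider on the curve $s(\lambda u)$ the $\lambda$-connection associated with the operator $\lambda^2\partial_z^2-\lambda^2U-Q$. Here $U$ is the potential of $T(\lambda u)$ and $Q\,dz^2=q\in W$. For $\lambda\ne0$ its monodromy is $\Hol(T(\lambda u)+\lambda^{-2}q)$. For $\lambda=0$ it is the point of the Hitchin section over $q$.

Let us transport this object isomonodromically to $x$. Write $s_j(\lambda u)=\lambda\sigma_j$, where $\sigma_j$ is holomorphic in $(\lambda,u)$. If the $\lambda$-connection is $\lambda d+\phi(z)dz$ on the $j$th disc, then the transport reglues the bundle by the time-one solution of
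\[
\frac{d\Theta}{d\theta}=-\frac{\sigma_j}{z_j}\,\phi\Big(z_j+\theta\,\frac{\lambda\sigma_j}{z_j}\Big)\Theta,\qquad\Theta(0)=1 .
\]
This is holomorphic also at $\lambda=0$. We obtain a holomorphic map $\Phi(\lambda,u,q)\in\M_\Hod$ with $\Phi(\lambda,0,0)=\Sigma(\lambda)$. For $\lambda\ne0$, it parametrizes a neighborhood of $\rho_x$ in $\cB_x$.

For $\lambda=0$, the bundle is reglued by $\exp(-\sigma_j\phi/z_j)$. Here $\sigma=ds_0(u)$ is tangent to $\F$, and it is represented by the cocycle $\xi=(\sigma_jz_j^{-1}\partial_{z_j})$. At the origin, the first order deformation of the bundle in the direction $u$ is $-[\iota_\xi\phi]$. Its component in $H^1(A,T_A(-P))$ is $-[\xi]$, which is not zero for $u\ne0$. The directions $q$ do not change the bundle and are detected by the Hitchin map. Hence $\Phi$ is an immersion at the origin.

Finally, if $q\in W_x$ is principal, then the regluing translates the spectral line bundle by the exponential of $-[\iota_\xi\omega]\in H^1(X_q,\cO)$. Up to sign, this class is the $(0,1)$-part of the derivative of $[\omega]$ along a lift of $\sigma$ to $M$. So it lies in $V_q^{0,1}$, which is the Lie algebra of $B_q$. Hence $\Phi(0,u,q)\in B_q$. For the remaining $q$ we have $\Phi(0,u,q)\in\cH_\Dol$ by continuity.
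\qed

\subsection{Proof of Theorem \ref{t2}}
Since $\cB_x$ is invariant under conjugation, the submanifold of Lemma \ref{extend} and its conjugate glue to a germ $\mathcal Z$ of a submanifold of the twistor space along $\Sigma$. This germ is invariant under the real structure. By \eqref{tangent}, the normal bundle of $\Sigma$ in $\mathcal Z$ is the Rees bundle of the Hodge substructure $W_x\oplus\overline{W_x}$, so it is $\cO(1)^4$.

By Kodaira's theorem, the real sections of $\mathcal Z$ near $\Sigma$ fill out an open subset of each fiber of $\mathcal Z$. As we saw above, they are preferred sections. Hence for every $\lambda\ne0$, the map $\CS_\lambda$ takes a non-empty open subset of the smooth locus of $\cH_\Dol$ onto an open subset of the smooth locus of $\cH_B$.

Both varieties are irreducible, so the parts of their smooth loci that lie in $\M^\circ$ are connected and dense. There $\CS_\lambda$ and its inverse are real analytic. By analytic continuation and continuity,
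\begin{equation}\label{final}
\CS_\lambda(\cH_\Dol)=\cH_B\qquad\text{for all }\lambda\ne0 .
\end{equation}
For $\lambda=1$ this is the first statement of the theorem.

By \eqref{final} and (T1), the closure of $\C^*\times\cH_B$ in $\M_\Hod$ is obtained by adding $\cH_\Dol$. Since $\dim\cH_\Dol=4$ and $\C^*\times\cH_B$ has pure dimension 5, the Remmert--Stein theorem shows that this closure is analytic. It is invariant under $\C^*$, so it defines a closed analytic subset of the complete variety in (T3). By Chow's theorem this subset is algebraic, and its intersection with $\M_\dR$ is $\cH_\dR$. \qed

\end{document}
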